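\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem*{thm*}{Theorem}
\newtheorem*{prop*}{Proposition}
\newtheorem*{lem*}{Lemma}
\newtheorem*{cor*}{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathcal C}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ph}{\varphi}

\title[Mixing for Sobolev metrics on $\Diff(\R)$]{Topological mixing for Sobolev metrics of order greater than one on the diffeomorphism group of the real line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the long-time behaviour of geodesics of the right-invariant Sobolev metric of order $s>1$ on the diffeomorphism group of the real line. We prove that on the cone of velocities with nonnegative momentum the geodesic flow is topologically mixing on every energy level, modulo translations: a smooth solution can start arbitrarily close to any state and arrive arbitrarily close to a translate of any other state of the same energy. Hence every continuous translation-invariant conserved quantity on the cone is a function of the energy, the solitons are unstable in the energy norm, and a generic solution disperses completely and recondenses into one soliton infinitely often. The theorem fails for $s=1$, the Camassa--Holm equation. The proof rests on a strongly inelastic collision, in which a fast soliton fuses many slow ones into one.
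\end{abstract}

\maketitle

\section{Introduction}

Arnold \cite{Arnold} recognized the motion of an ideal fluid as a geodesic of a right-invariant metric on a diffeomorphism group, and Ebin and Marsden \cite{EM} turned this observation into a method for proving well-posedness. In one dimension the metrics of order one have a remarkably explicit theory. The homogeneous one leads to the Hunter--Saxton equation \cite{KM}, which is solved by a square-root map. This was shown by Lenells \cite{Lenells} on the circle and by Bauer, Bruveris and Michor \cite{BBM} on the line, where the map turns geodesics into straight lines. The non-homogeneous one leads to the completely integrable Camassa--Holm equation \cite{CH}. Its solitons scatter elastically \cite{BSS} and are stable in the energy norm \cite{CS}, and suitably decaying solutions split into them \cite{ET}.

For the Sobolev metrics of other orders $s$, most work has concerned global existence. Geodesics exist for all time if $s>3/2$ \cite{BEK,BV}; see \cite{BKP} for $s=3/2$ and \cite{BPV,Frac} for breakdown below the critical order. Much less is known about what the geodesics do, and in particular about how much of the order one theory survives. Fringer and Holm \cite{FH} showed that such equations still have solitons, which collide elastically in pairs, and they observed numerically that these solitons dominate the evolution. Constantin and Kolev \cite{CK} showed that on the circle the equations of integer order at least two are not bi-Hamiltonian with respect to a modified Lie--Poisson structure. This excludes one route to integrability, but it does not exclude further conservation laws or regular dynamics.

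We show that for every $s>1$ the dynamics in the energy space is at the opposite extreme from integrability. Let $\|\cdot\|$ be the $H^s$-norm defining the metric, and let $\C$ be the cone of all $u\in H^s(\R)$ whose momentum $(1-\partial_x^2)^su$ is a nonnegative measure. This cone is invariant, and the flow on it is global and continuous. Our main theorem is proved in Sect.~\ref{main}.

\begin{thm*}
Let $s>1$, let $u_0,u_1\in\C$ with $\|u_0\|=\|u_1\|>0$, and let $\ep>0$. For every sufficiently large $T$ there are $\xi\in\R$ and a smooth geodesic in $\Diff_{\mathcal S}(\R)$ whose velocity $u(t)$ lies in $\C$, has norm $\|u_0\|$, and satisfies
\[
\|u(0)-u_0\|<\ep,\qquad \|u(T,\cdot+\xi)-u_1\|<\ep .
\]
\end{thm*}

Here $\Diff_{\mathcal S}(\R)$ is the group of diffeomorphisms that differ from the identity by a rapidly decreasing function, as in \cite{BBM}. Since nonnegative momentum travels to the right, we compare states up to translation.

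The theorem is a form of the quasi-ergodic hypothesis. Modulo translations, a generic orbit is dense in its energy level in $\C$ (Sect.~\ref{generic}). In particular, there is no soliton resolution in the energy space. Every continuous translation-invariant conserved quantity is a function of the energy on $\C$, and on all of $H^s(\R)$ if it is real-analytic (Sect.~\ref{laws}). Taking $u_0$ to be a soliton shows that an arbitrarily small perturbation can destroy it. The theorem is false for $s=1$ (Sect.~\ref{remarks}), so the Camassa--Holm equation lies exactly at the edge of this behaviour. We know of no earlier mixing result of this kind for an Euler--Arnold equation.

The key step is the fusion theorem of Sect.~\ref{fusion}. A fast soliton that runs into $\ell$ slow ones, each of speed about $\delta/\ell$, leaves behind essentially one soliton of speed about $\delta$. The energy of the slow part is thus multiplied by about $\ell$, at the expense of the fast soliton. Repeating this collision, we dissolve any state into slow solitons at an arbitrarily small cost in the initial data. Running it backwards, we let a small seed collect all their energy. Two such orbits, one of them reversed in time, are then joined along the resulting large soliton.

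Several ideas have precedents. The scattering argument of Sect.~\ref{scattering} is in the spirit of Moser's treatment of the Toda lattice \cite{Moser}. Inelastic soliton collisions were established for the quartic KdV equation by Martel and Merle \cite{MM}. Long orbits built from a prescribed chain of interactions appear in \cite{CKSTT}, and a Baire argument is combined with such orbits in \cite{Hani}. The statement itself resembles Shnirelman's theorem \cite{Shn} on connecting steady ideal flows by small external forces, but here there is no force.

Sect.~\ref{metrics} constructs the flow on $\C$, and Sect.~\ref{solitons} treats the scattering of multi-solitons. Sect.~\ref{sec:fusion} contains the fusion theorem. Sect.~\ref{diagrams} shows how collisions can be concatenated, and Sect.~\ref{mixing} proves the main results.

\section{Right-Invariant Sobolev Metrics on the Real Line}\label{metrics}

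\subsection{Setting}
Fix $s>1$. Let $A=c_s(1-\partial_x^2)^s$, with $c_s>0$ chosen so that the Green's function $G=A^{-1}\delta_0$ satisfies $G(0)=1$. We write $\langle u,v\rangle=\int Au\cdot v\,dx$, and we call $\|u\|^2=\langle u,u\rangle$ the \emph{energy}. Since $u(x)=\langle u,G(\cdot-x)\rangle$, we have
\begin{equation}\label{sup}
\|u\|_\infty\le\|u\| .
\end{equation}
Right translation of this inner product gives a metric on $\Diff_{\mathcal S}(\R)$. Its geodesic equation is
\begin{equation}\label{geo}
\boxed{\;\ph_t\circ\ph^{-1}=u,\qquad m=Au,\qquad m_t+(um)_x+u_xm=0.\;}
\end{equation}
The equation is invariant under translations of $t$ and $x$, under the \emph{scaling} $u\mapsto\lambda u(\lambda t,x)$ with $\lambda>0$, and under the \emph{reversal} $u\mapsto u(-t,-x)$. All of these preserve
\[
\C=\{u\in H^s(\R): Au\ge0\}.
\]
We put $\Sigma_E=\{u\in\C:\|u\|^2=E\}$. The letters $C$ and $\kappa$ denote positive constants that may change from line to line.

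\subsection{The Green's Function}\label{green}
We put $h=1-G$, and $g(r)=-G'(r)$ for $r>0$.

\begin{lem*}
The function $G$ is even, positive, $C^1$, and smooth away from $0$, and $g>0$. There are exponents $0<\beta<\alpha<1$ such that:
\begin{enumerate}
\item[(G1)] $|G'|\le CG$ and $G(x)+|x|^{1-\alpha}|G''(x)|\le Ce^{-|x|/2}$. In particular $G'$ is $\alpha$-H\"older, $G''\in L^1$, and $h(r)\le Cr^{1+\alpha}$.
\item[(G2)] $rg(r)\le Ch(r)$ for $r>0$, and $h(r)^\beta\le Cg(r)$ for $0<r\le2$.
\item[(G3)] $G(r')\le Cg(r)$ for $r\ge2$ and $|r-r'|\le1$.
\end{enumerate}
\end{lem*}

\begin{proof}
Let $\nu=s-\frac12$. In terms of modified Bessel functions, $G(r)=cr^\nu K_\nu(r)$ and $g(r)=cr^\nu K_{\nu-1}(r)$ with $c>0$. We use their standard asymptotics \cite[Chap.~10]{DLMF}. As $r\to\infty$, each of $G$, $g$, $G''$ is comparable to $r^{s-1}e^{-r}$. As $r\to0$ we have $|G''|\le Cg/r$, and $g$ is comparable to $r^{2s-2}$, $r\log(1/r)$ or $r$ according as $s<\frac32$, $s=\frac32$ or $s>\frac32$. In each case $h$ is comparable to $rg$ near $0$. We may therefore take $\alpha=2s-2$, $\beta=(2s-2)/(2s-1)$ if $s<\frac32$, and $\alpha=\frac34$, $\beta=\frac12$ otherwise.
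\end{proof}

\subsection{The Flow on the Cone}\label{flow}
For $u\in\C$ the momentum $m=Au$ is a Radon measure. Testing it against sums of translates of a bump function gives $\sum_{j\in\mathbb Z}m([j,j+1))^2\le C\|u\|^2$. If $m$ has compact support, then
\begin{equation}\label{energy}
u=G*m,\qquad \|u\|^2=\iint G(x-y)\,m(dx)\,m(dy).
\end{equation}
By (G1) this gives the opposite inequality. So the truncations of any momentum converge in the energy norm, and \eqref{energy} holds on all of $\C$. Discretizing or mollifying a truncation shows that finite sums of point masses, and also momenta in $C_c^\infty(\R)$, give dense subsets of $\C$.

The following theorem uses the Lagrangian method of \cite{EM}; for $s=1$ compare \cite{CM}.

\begin{thm*}
Let $u_0\in\C$ and $m_0=Au_0$. The equation
\begin{equation}\label{lag}
\ph_t(t,x)=\int G\big(\ph(t,x)-\ph(t,y)\big)\,\frac{m_0(dy)}{\ph_x(t,y)},\qquad\ph(0)=\Id,
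\end{equation}
has a unique global solution with $\ph-\Id\in C^1(\R,C^1_b(\R))$ and $\inf_x\ph_x(t,x)>0$. Put
\[
m(t)=\ph(t)_*\big(m_0/\ph_x(t)\big),\qquad S_tu_0=u(t)=G*m(t).
\]
Then $u$ solves \eqref{geo} in the sense of distributions, $\|S_tu_0\|=\|u_0\|$, and each map $S_t:\C\to\C$ is continuous. If $m_0\in C_c^\infty(\R)$, then $\ph$ is a smooth geodesic in $\Diff_{\mathcal S}(\R)$.
\end{thm*}

\begin{proof}
Suppose $K^{-1}\le\ph',\psi'\le K$. By (G1) and the mean value theorem we have, for $i=0,1$,
\[
\big|G^{(i)}(\ph(x)-\ph(y))-G^{(i)}(\psi(x)-\psi(y))\big|\le C_Ke^{-|x-y|/(3K)}\|\ph'-\psi'\|_\infty .
\]
The mass of $m_0$ on unit intervals is bounded. Hence the right side of \eqref{lag} is a locally Lipschitz vector field on an open subset of $\Id+C^1_b$, and there is a unique local solution. It satisfies $\ph_t=u\circ\ph$, and differentiating $m(t)$ gives \eqref{geo}. The bound on $\sum_j m_0([j,j+1))^2$ allows us to differentiate \eqref{energy} under the integral:
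\[
\frac d{dt}\|u\|^2=\iint\big[G'(x-y)(u(x)-u(y))-G(x-y)(u_x(x)+u_x(y))\big]\,m(dx)\,m(dy)=0 .
\]
Now $|u_x|\le Cu\le C\|u_0\|$ by (G1) and \eqref{sup}. Thus $|\log\ph_x|\le C\|u_0\||t|$, and the solution is global.

Let $u_0^k\to u_0$ in $\C$. By (G1) the fields $u^k(t)$ are bounded in $C^{1,\alpha}_b$, and so are $\ph^k(t)-\Id$ for bounded $t$. Along a subsequence, $\ph^k$ and $\ph^k_x$ converge locally uniformly. The measures $m_0^k$ converge vaguely and have uniformly bounded mass on unit intervals. So the limit solves \eqref{lag} and equals $\ph$. It follows that $u^k(t)\to u(t)$ weakly. The norms converge too, so the convergence is strong.

Finally let $m_0\in C_c^\infty$. If $\ph(t)$ is $C^k$, then $m(t)=(m_0/\ph_x^2)\circ\ph^{-1}$ lies in $C_c^{k-1}$. Since $G''\in L^1$, the field $u(t)$ is then $C^{k+1}$, and so is its flow. By induction everything is smooth. All derivatives of $u$ decay exponentially in $x$, locally uniformly in $t$.
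\end{proof}

\section{Multi-Solitons and Their Scattering}\label{solitons}

\subsection{Particles and Blocks}\label{blocks}
If $m_0$ is a finite sum of point masses, Theorem~\ref{flow} gives a \emph{multi-soliton}
\[
u(t,x)=\sum_{i=1}^Np_i(t)\,G(x-q_i(t)),\qquad q_1<\dots<q_N,\quad p_i>0 .
\]
We call $(q_i,p_i)$ its \emph{particles}. They satisfy the equations of \cite{FH,HM},
\begin{equation}\label{ode}
\dot q_i=u(q_i),\qquad\dot p_i=-p_i\,u_x(q_i).
\end{equation}
A \emph{block} is a set $B$ of consecutive indices. We put
\[
P_B=\sum_{i\in B}p_i,\qquad E_B=\sum_{i,j\in B}p_ip_jG(q_i-q_j),\qquad Q_B=\sum_{i,j\in B}p_ip_jh(q_i-q_j),
\]
so that $Q_B=P_B^2-E_B$. For the block of all particles these quantities are conserved, and we omit the index. Momentum always moves towards the right:
\begin{equation}\label{mono}
\frac d{dt}\sum_{i\ge k}p_i=\sum_{j<k\le i}p_ip_j\,g(q_i-q_j)\ge0 .
\end{equation}

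\begin{lem*}
Let $\Delta_B$ be the distance between the particles in $B$ and the remaining ones. If $F_B$ is any of $P_B,E_B,Q_B$, then $|\dot F_B|\le CP\,G(\Delta_B)\,F_B$, where $C$ depends only on $s$.
\end{lem*}

\begin{proof}
Let $v$ be the part of $u$ generated by the particles outside $B$. On the convex hull of $B$ we have $v\le PG(\Delta_B)$ and $|v_x|\le Cv$. The terms of \eqref{ode} that involve only $B$ conserve $F_B$. So $\dot P_B=-\sum_{i\in B}p_iv_x(q_i)$. With $K=G$ or $K=h$, the derivative of $E_B$ or $Q_B$ is
\[
\sum_{i,j\in B}p_ip_j\big[K'(q_i-q_j)(v(q_i)-v(q_j))-K(q_i-q_j)(v_x(q_i)+v_x(q_j))\big].
\]
For $K=G$ we use $|G'|\le CG$. For $K=h$ we use the mean value theorem for $v$ and $rg(r)\le Ch(r)$.
\end{proof}

\subsection{Asymptotic Behaviour}\label{scattering}

\begin{thm*}
For every multi-soliton there are numbers $0<c_1^+<\dots<c_N^+$, $c_1^->\dots>c_N^->0$ and $b_i^\pm$ such that
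\[
|p_i(t)-c_i^\pm|+|q_i(t)-c_i^\pm t-b_i^\pm|\le Ce^{-\kappa|t|}\qquad\text{for }\pm t\ge0 .
\]
\end{thm*}

We call $c_i^-$ and $c_i^+$ the \emph{incoming} and \emph{outgoing speeds}, and the lines $x=c_i^\pm t+b_i^\pm$ the \emph{asymptotes}. For either sign, $P=\sum c_i^\pm$ and $E=\sum(c_i^\pm)^2$. Scaling multiplies all speeds by $\lambda$, and reversal exchanges incoming and outgoing speeds.

\begin{proof}
By reversal it suffices to let $t\to+\infty$. By \eqref{mono}, each $p_i$ has a limit $c_i\ge0$, and $p_ip_jg(q_i-q_j)$ is integrable for $j<i$. Call $i$ \emph{heavy} if $c_i>0$. The distance of two heavy particles is Lipschitz in $t$, and $g$ of it is integrable. So it tends to $0$ or to $\infty$. The heavy particles therefore form groups, each shrinking to a point, whose mutual distances diverge. Let $X_a$ be the position of one member of the group $a$, and let $M_a>0$ be the limiting momentum of that group. Then, uniformly in $x$,
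\[
u(t,x)=\sum_aM_aG(x-X_a(t))+o(1).
\]

Take any particle $i$ and put $y=q_i-X_a$. While $y$ is in a fixed compact subset of $\R\setminus\{0\}$, we have $\dot y=-M_ah(y)+o(1)$, which is eventually negative and bounded away from zero. Hence $y\to0$ or $|y|\to\infty$. Let $B_a$ be the block of particles with $q_i-X_a\to0$; their velocities tend to $M_a$. The velocities of the remaining particles tend to $0$. If there were any, they would form a block $B$ on the far left with $\Delta_B\ge\kappa t$ for large $t$. By Lemma~\ref{blocks}, $P_B$ would have a positive limit. This is impossible, as $B$ contains no heavy particle.

So every particle belongs to some $B_a$. By (G3), $G(\Delta_{B_a})\le C\sum_{b\ne a}g(|X_a-X_b|)$ for large $t$, and this is integrable. If $B_a$ had two elements, $Q_{B_a}$ would have a positive limit by Lemma~\ref{blocks}, although the diameter of $B_a$ tends to $0$. Thus each $B_a$ is a single particle. Consequently all $c_i$ are positive, all gaps diverge, $\dot q_i-p_i$ is integrable, and $c_1\le\dots\le c_N$.

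Suppose that $c_k=\dots=c_l=c$ is a maximal run of equal limits with $k<l$. The other particles recede from this run linearly in time. Particles on the left increase $p_l$, and particles on the right decrease $p_k$. Hence $\dot p_l\ge-Ce^{-\kappa t}$ and $\dot p_k\le Ce^{-\kappa t}$. Integrating from $t$ to $\infty$ gives $p_l-p_k\le Ce^{-\kappa t}$. Then $q_l-q_k$ is bounded above, a contradiction. So the $c_i$ are distinct, all gaps grow linearly, and the exponential estimates follow from \eqref{ode}.
\end{proof}

\subsection{Stability of a Collision}\label{stability}
For a curve $(q,p)$ put $Z(t)=(p(t),q(t)-tp(t))$. For a multi-soliton, $Z(\pm\infty)=(c^\pm,b^\pm)$.

\begin{lem*}
For every multi-soliton $(q,p)$ there are $C,\ep_0>0$ with the following property. Let $(\tilde q,\tilde p)$ satisfy \eqref{ode}, up to an additive error $f(t)$, on an interval $I\ni t_0$. If
\[
\ep:=|\tilde Z(t_0)-Z(t_0)|+\int_I(1+|t|)\,|f(t)|\,dt\le\ep_0,
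\]
then $|\tilde Z-Z|\le C\ep$ on $I$.
\end{lem*}

\begin{proof}
Write \eqref{ode} as $\dot q=p+F_1$, $\dot p=F_2$, where $F_1,F_2$ contain the interactions of distinct particles. Then $\dot Z=(F_2,F_1-tF_2)$. On a ball of small fixed radius around $Z(t)$, all gaps are at least $\kappa(1+|t|)$, by Theorem~\ref{scattering}. On this ball the right side is Lipschitz in $Z$ with constant $C(1+|t|)^2e^{-\kappa|t|/2}$, which is integrable over $\R$. Gronwall's inequality gives the claim, and it also shows that $\tilde Z$ stays in the ball if $\ep_0$ is small.
\end{proof}

\begin{cor*}
Each of the two maps $(q(0),p(0))\mapsto(c^\pm,b^\pm)$ is a homeomorphism onto an open subset of $\R^{2N}$.
\end{cor*}

\begin{proof}
The lemma with $t_0=0$ gives continuity, and letting $t_0\to\pm\infty$ gives injectivity. Now apply invariance of domain.
\end{proof}

\subsection{Collisions of Two Solitons}\label{two}
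For $N=2$ the conservation of $P$ and $Q$ shows that the incoming and outgoing speeds are the same two numbers \cite{FH}. Every pair $c>c'>0$ occurs: take $p_1=p_2=(c+c')/2$ and choose the gap $r$ so that $p_1p_2h(r)=cc'$. We fix one such solution for each pair.

Translating a multi-soliton by $(\tau,\xi)$ changes the intercept of an asymptote of speed $c$ by $\xi-c\tau$. Two asymptotes of different speeds can therefore be placed at will. For our two-soliton, the outgoing asymptote of either speed is the incoming one of that speed, shifted by an amount that depends only on $c$ and $c'$.

\section{Fusion of Slow Solitons}\label{sec:fusion}

\subsection{The Fusion Theorem}\label{fusion}

\begin{thm*}
For every $\theta\in(0,\frac12]$ there is $\rho_0\in(0,1)$ such that for every $\rho\in(0,\rho_0)$ there is a multi-soliton with the following properties.
\begin{enumerate}
\item Its two largest outgoing speeds are $1$ and $\rho$.
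\item The squares of the other outgoing speeds sum to less than $\theta\rho^2$.
\item The squares of all incoming speeds but the largest sum to less than $\theta\rho^2$.
\end{enumerate}
\end{thm*}

By conservation of energy, the largest incoming speed $c$ then satisfies
\begin{equation}\label{loss}
\tfrac12\rho^2\le c^2-1\le\tfrac32\rho^2 .
\end{equation}

\begin{proof}
Fix an integer $\ell\ge2$ and let $\delta>0$ be small. We number the particles $0,\dots,\ell$ and start from
\[
q_i(0)=i\quad(0\le i\le\ell),\qquad p_0(0)=1,\qquad p_i(0)=\delta/\ell\quad(1\le i\le\ell).
\]
Let $B=\{1,\dots,\ell\}$, $y_i=q_i-q_0$ and $D=q_\ell-q_1$. We have $p_0+P_B=1+\delta$. By \eqref{mono}, $P_B$ and $p_\ell$ increase and $p_0$ decreases. The conserved quantity $Q$ satisfies
\begin{equation}\label{Q}
Q=Q_B+2p_0\sum_{i\in B}p_ih(y_i),\qquad 2h(1)\delta\le Q\le3\delta .
\end{equation}
The symbol $o(1)$ refers to $\delta\to0$ with $\ell$ fixed.

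\emph{Step 1: the incoming speeds.} For $t\le0$ we have $p_0\ge1$ and $P_B\le\delta$, so $\dot y_1\le-h(y_1)+\delta$. If $\delta\le h(1)/2$, this gives $y_1(t)\ge1+h(1)|t|/2$. Also $E_B(0)\le\delta^2\ell^{-1}\sum_{n\in\mathbb Z}G(n)$. Lemma~\ref{blocks} now yields
\begin{equation}\label{in}
\sum_{i\in B}(c_i^-)^2=E_B(-\infty)\le C_0\,\delta^2/\ell,
\end{equation}
with $C_0$ independent of $\ell$. From now on constants may depend on $\ell$.

\emph{Step 2: the approach.} On bounded time intervals, $y_i$ and $\pi_i=p_i/\delta$ converge as $\delta\to0$ to the solution of
\[
\dot y_i=-h(y_i),\qquad\dot\pi_i=g(y_i)\,\pi_i\qquad(i\in B).
\]
For this limit system $y_i(t)\to0$ as $t\to\infty$, and $\pi_ih(y_i)=h(i)/\ell$. The integral $I=\int_{y_1}^{y_\ell}dr/h(r)$ is constant in time. Hence $D\le Ih(y_\ell)$. Since $(\log h)'\le C/h$, we also have $h(y_\ell)\le e^{CI}h(y_1)$. It follows that $D\sum\pi_i$ and $\sum\pi_i/\pi_\ell$ stay bounded, while $\sum\pi_i\to\infty$.

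So there is a constant $J\ge1$ with the following property. For every $M$ there is a time $T_0$ such that, for all small $\delta$,
\begin{equation}\label{T0}
y_1<1,\quad P_B\ge M\delta,\quad P_BD\le J\delta,\quad p_\ell\ge P_B/J\qquad\text{at }t=T_0 .
\end{equation}
We shall fix $M\ge\max(2J,7/h(1))$ below. The constants in Step 3 do not depend on $M$.

\emph{Step 3: the exchange of momentum.} Let $T_1$ be the first time after $T_0$ with $y_1=1$; it exists by Theorem~\ref{scattering}. Put $T_2=T_1+\delta^{-\alpha/2}$. At $T_1$ we have $p_0P_B\le3\delta/(2h(1))$ by \eqref{Q}, so the smaller of $p_0$ and $P_B$ is at most $3\delta/h(1)$. As $P_B\ge M\delta$, it is $p_0$. Thus
\begin{equation}\label{after}
p_0\le C\delta,\qquad P_B\ge\tfrac12\qquad\text{for }t\ge T_1 .
\end{equation}

The logarithmic derivatives of $D$, $1/P_B$ and $1/p_\ell$ are all averages of $u_x$ over $[q_1,q_\ell]$. Since $u_x$ is $\alpha$-H\"older,
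\begin{equation}\label{PD}
\Big|\frac d{dt}\log(P_BD)\Big|+\Big|\frac d{dt}\log\frac{p_\ell}{P_B}\Big|\le CD^\alpha .
\end{equation}
We claim that
\begin{equation}\label{boot}
P_BD\le2J\delta,\qquad p_\ell\ge P_B/(2J)\qquad\text{on }[T_0,T_2].
\end{equation}
Assume that \eqref{boot} holds up to some time $t_*\le T_2$. On $[T_0,t_*]$ we then have $D\le1$ and
\begin{equation}\label{QB}
Q_B\le P_B^2\,h(D)\le CP_B^2D^{1+\alpha}\le C\delta^{1+\alpha}.
\end{equation}
For small $\delta$, \eqref{Q} therefore gives
\[
p_0\sum_{i\in B}p_ih(y_i)\ge\kappa\delta,\qquad h(y_\ell)\le h(y_1)+CD\le\frac{C\delta}{p_0P_B}.
\]
Before $T_1$ all $y_i$ are at most $2$, so $g(y_i)\ge\kappa\,h(y_i)h(y_\ell)^{\beta-1}$ by (G2). Hence
\[
\dot P_B=p_0\sum_{i\in B}p_ig(y_i)\ge\kappa\,\delta^\beta(p_0P_B)^{1-\beta}.
\]
We use $z=P_B$ as the variable of integration before $T_1$, and $D\le4J\delta$ after $T_1$. This gives
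\begin{align*}
\int_{T_0}^{t_*}D^\alpha dt&\le C\delta^{\alpha-\beta}\int_{M\delta}^{1+\delta}z^{\beta-\alpha-1}(1+\delta-z)^{\beta-1}dz+C\delta^{\alpha/2}\\
&\le C\big(M^{\beta-\alpha}+\delta^{\alpha-\beta}+\delta^{\alpha/2}\big).
\end{align*}
Since $\beta<\alpha$, the right side is as small as we please if first $M$ is large and then $\delta$ is small. By \eqref{T0} and \eqref{PD}, the inequalities \eqref{boot} then hold on $[T_0,t_*]$ with $\frac32J$ in place of $2J$. The claim follows by continuity.

On $[T_1,T_2]$ we have $\dot y_1\ge P_B(G(D)-G(y_1))-p_0\ge h(1)/4$ whenever $y_1\ge1$. So $R:=y_1(T_2)\to\infty$ as $\delta\to0$. From \eqref{Q}, \eqref{after} and \eqref{QB} we conclude that
\begin{equation}\label{p0}
p_0(T_2)=(1+o(1))\,Q/2 .
\end{equation}

\emph{Step 4: the outgoing speeds.} We show that the energy $p_0(T_2)^2$ remains with the slow particles. For $t\ge T_2$ we have $\dot q_\ell\ge p_\ell\ge1/(4J)$. Put
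\[
\mu=\frac1{4J(\ell+2)},\qquad r(t)=R+t-T_2,\qquad f_j(t)=q_j(t)-q_0(T_2)-(j+1)\mu r(t).
\]
Then $f_\ell>0$ for all $t\ge T_2$, and $f_0(T_2)<0<f_1(T_2)$.

Let $B_k=\{0,\dots,k\}$, and suppose that at some time $f_0,\dots,f_k\le0<f_{k+1}$. Then $\Delta_{B_k}\ge\mu r(t)$. Since $Q\ge2P_{B_k}p_\ell\,h(\mu R)$, we get $P_{B_k}\le C\delta$. Hence $\dot q_j\le C\delta+2G(\mu R)<\mu$ for $j\le k$, so that $f_0,\dots,f_k$ are decreasing. It follows that there is a nondecreasing step function $k(t)\le\ell-1$, with $k(T_2)=0$, such that $f_0,\dots,f_{k(t)}\le0<f_{k(t)+1}$ for all $t\ge T_2$.

At a jump of $k(t)$ the energy $E_{B_{k(t)}}$ increases, because $G>0$. Between the jumps, Lemma~\ref{blocks} bounds the total change of its logarithm by $C\int_R^\infty G(\mu r)\,dr=o(1)$. With \eqref{p0} we obtain
\[
\sum_{i<\ell}(c_i^+)^2\ge(1-o(1))\,Q^2/4 .
\]
On the other hand, $1+\delta\ge c_\ell^+\ge E/P\ge1/(1+\delta)$ and $Q\ge2c_\ell^+\sum_{i<\ell}c_i^+$. So $\sum_{i<\ell}c_i^+\le(1+\delta)Q/2$. Since $c_{\ell-1}^+$ is the largest term of this sum, the two estimates force
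\begin{equation}\label{out}
c_{\ell-1}^+=(1+o(1))\,Q/2,\qquad\sum_{i<\ell-1}c_i^+=o(\delta).
\end{equation}

\emph{Step 5: conclusion.} By \eqref{Q} and \eqref{out}, $c_{\ell-1}^+\ge h(1)\delta/2$ for small $\delta$. Choose $\ell$ with $C_0/\ell<\theta h(1)^2/4$, and scale the solution by $1/c_\ell^+$. For all small $\delta$, \eqref{in} and \eqref{out} give (1)--(3) with $\rho=c_{\ell-1}^+/c_\ell^+$. By Corollary~\ref{stability} this ratio is continuous in $\delta$, and it tends to $0$ with $\delta$. So it takes every sufficiently small positive value.
\end{proof}

\subsection*{Remark}
The estimate \eqref{QB} shows the role of the order. While the block $B$ takes over the momentum of the fast soliton, it is compressed to a diameter of order $\delta$. The momentum that it later sheds is of the order of $Q_B$. This is $o(\delta)$ because $G$ is flat at its maximum. For $s=1$ the function $G=e^{-|x|}$ has a corner, and $Q_B$ is of order $\delta$.

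\section{Collision Diagrams}\label{diagrams}

\subsection{Diagrams}
A \emph{diagram} consists of finitely many vertices and edges in the $(t,x)$-plane. The vertices $v=(t_v,x_v)$ have distinct times $t_v\ge0$, and one of them is the \emph{root} $o=(0,0)$. An edge $e$ is a segment or a forward ray on a line $x=c_et+b_e$ with speed $c_e>0$. Either it begins at a vertex, or it is \emph{free}, which means that it begins at a point $(0,b_e)\ne o$. Segments end at vertices, and all free edges are segments.

Each vertex $v$ is labelled by a multi-soliton $U_v$. The outgoing speeds of $U_v$ are the speeds of the edges beginning at $v$. For $v\ne o$, its incoming speeds are the speeds of the edges ending at $v$. Some rays may be marked as \emph{discarded}; all other edges are \emph{retained}. We require:
\begin{enumerate}
\item[(D1)] At most two of the edges ending at any vertex are not free.
\item[(D2)] Free edges begin at distinct points, and no retained edge contains a vertex in its interior. Away from the vertices, retained edges meet only in transversal \emph{crossings} of exactly two edges.
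\item[(D3)] There is $a>0$ such that the squared speeds of the discarded rays sum to less than $a^2$, and such that, whenever a discarded ray begins at $v$, all retained edges satisfy $x>x_v+a(t-t_v)$ for $t>t_v$.
\end{enumerate}
Discarded rays may meet each other in any way. They stand for particles that stay behind and that we need not follow.

\subsection{Realizing a Diagram}\label{gluing}

\begin{thm*}
For every diagram there are constants $\sigma_e,\tau_v,\xi_v$ such that the multi-solitons $W_L$ with initial values
\begin{equation}\label{WL}
W_L(0)=U_o(0)+\sum_{e\ \mathrm{free}}c_e\,G(\cdot-Lb_e-\sigma_e)
\end{equation}
have the following properties as $L\to\infty$.
\begin{enumerate}
\item For every vertex $v$, $W_L(Lt_v+\tau_v,\cdot+Lx_v+\xi_v)\to U_v(0)$ weakly in $H^s$.
\item If there are $n$ retained rays and their speeds are distinct, then the $n$ largest outgoing speeds of $W_L$ converge to these speeds.
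\end{enumerate}
\end{thm*}

The particles added in \eqref{WL} move away from each other and from $U_o(0)$ as $L\to\infty$. So, for every fixed $w\in H^s$,
\begin{equation}\label{cost}
\|W_L(0)-w\|^2\to\|U_o(0)-w\|^2+\sum_{e\ \mathrm{free}}c_e^2 .
\end{equation}

\begin{proof}
\emph{Matching the asymptotes.} Subdivide the retained edges at the crossings, and label each crossing by the two-soliton of Sect.~\ref{two}. We first assign an offset $\sigma_e$ to each subdivided edge and a translation $(\tau_v,\xi_v)$ to each vertex and crossing. They will be such that the asymptotes of the translated $U_v$ are the lines $x=c_et+\sigma_e$ of the edges at $v$. (At the root this concerns only the outgoing asymptotes.)

Across a crossing the offset must change by a constant that depends only on the two speeds. So the offset on one part of an original edge determines it on all parts. Put $(\tau_o,\xi_o)=0$, and treat the other vertices in order of time. When we reach $v$, the offsets are already determined on the non-free edges ending at $v$. There are at most two of these, and their speeds differ, so a translation of $U_v$ matches them. This determines the offsets of the other edges at $v$. At the end, each crossing is translated to match its two incoming lines.

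Let $U_v^L$ be $U_v$ translated by $L(t_v,x_v)+(\tau_v,\xi_v)$. Since $v$ lies on each of its edges, the asymptotes of $U_v^L$ are the lines
\begin{equation}\label{lines}
x=c_et+Lb_e+\sigma_e .
\end{equation}
In \eqref{WL} we use the offset of the first part of each free edge.

\emph{Cutting the diagram into slabs.} Choose a small $\eta>0$. Cut the half-plane $t\ge0$ at the times that lie $\eta$ before or after a vertex or crossing. In each slab, consider the retained edges together with the discarded rays that begin in this slab. By (D2) they form disjoint \emph{pieces}, each of which is a single edge or a star around one vertex or crossing. In a bounded slab the pieces have positive distance from each other.

At the end of its slab, the particle of a discarded ray is transferred to a block $B$. Fix $a'<a$ such that the squared speeds of the discarded rays still sum to less than $a'^2$. Let $\omega(t)$ be the maximum of $x_v+a'(t-t_v)$ over the vertices whose discarded rays have been transferred by time $t$. By (D3), if $\eta$ is small, all pieces lie at a positive distance to the right of the graph of $\omega$.

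\emph{Following the solution.} Call a quantity \emph{negligible} if it is $O(e^{-\kappa L})$ for some $\kappa>0$. Powers of $L$ do not affect this notion. We prove the following by induction over the slabs, enlarged by the factor $L$.
\begin{enumerate}
\item[(a)] The particles belonging to a piece differ negligibly from the corresponding $U_v^L$, or from the single soliton on the line \eqref{lines}.
\item[(b)] The block $B$ lies in $x\le L\omega(t/L)$, and $E_B$ differs by $o(1)$ from the sum of the squared speeds of the rays transferred so far.
\end{enumerate}
At $t=0$, (a) holds by \eqref{WL} and $B$ is empty. At a cut, each adjacent $U_v^L$ is negligibly close to its asymptotes, by Theorem~\ref{scattering}. So (a) passes from the end of one slab to the start of the next. Newly transferred particles have speeds less than $a'$ and are far from each other and from $B$, so (b) passes as well.

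Within a slab we argue by continuity. As long as the particles of the pieces stay within distance $1$ of their reference positions and $B$ stays in $x\le L\omega(t/L)+1$, different pieces and $B$ are at distance at least $\kappa L$. Their mutual influence is then negligible. Lemma~\ref{stability} gives (a) for each piece. Lemma~\ref{blocks} shows that $E_B$ changes negligibly. By \eqref{sup}, the velocity of any particle in $B$ is at most $\sqrt{E_B}$ plus a negligible term, so it is less than $a'$. This gives (b) and closes the argument.

Statement (1) follows from (a), since the particles outside the star of $v$ are at distance at least $\kappa L$ from it and have bounded total momentum.

For (2) consider the last, unbounded slab. The retained rays have distinct speeds and no longer cross. By (D3) their speeds are at least $a$. Their distances from each other and from $B$ are therefore at least $\kappa(L+t)$. The same continuity argument applies for all later times, now allowing a position error $1+\kappa t/4$. It shows that the momenta of the $n$ rightmost particles change negligibly. Their limits are the $n$ largest outgoing speeds.
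\end{proof}

\section{Mixing on the Energy Levels}\label{mixing}

\subsection{Dissolving a Multi-Soliton}\label{dissolve}

\begin{prop*}
Let $U$ be a multi-soliton and $\ep,d>0$. There is a multi-soliton $U'$ with $\|U'(0)-U(0)\|<\ep$ whose outgoing speeds are all at most $2d$.
\end{prop*}

\begin{proof}
Let $E$ be the energy of $U$. Choose $\theta\le\frac12$ with $6\theta E<\ep^2$. Choose $\rho<\rho_0(\theta)$ with $\rho^2(E+d^2)<d^2$, and let $V$ be the multi-soliton of Theorem~\ref{fusion}. We modify $U$ in steps, decreasing
\[
\Phi=\sum_i\big((c_i^+)^2-d^2\big)_+ ,
\]
which is initially at most $E$.

Suppose that the current multi-soliton $U_o$ has largest outgoing speed $c>2d$. Then $c^2\le\Phi+d^2\le E+d^2$. Scale $V$ by the factor $\lambda$ that makes its largest incoming speed equal to $c$. By \eqref{loss},
\[
d<c/2\le\lambda<c,\qquad\Gamma:=c^2-\lambda^2\ge\tfrac12\lambda^2\rho^2\ge\tfrac12d^2\rho^2 .
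\]
The outgoing speeds of the scaled $V$ are $\lambda$ and numbers at most $\lambda\rho<d$. By Corollary~\ref{stability} we can perturb $U_o$ arbitrarily little, keeping $c$ fixed, so that its other outgoing speeds differ from these.

Form the diagram with root $U_o$ and one further vertex $v=(1,c)$, labelled by the scaled $V$. The fastest edge from the root ends at $v$. The other edges ending at $v$ are free. They are slower, so they lie to the right of all edges from the root and cross nothing. Every remaining intersection involves one ray from $o$ and one ray from $v$. Thus (D1)--(D3) hold with no discarded rays.

Apply Theorem~\ref{gluing} and \eqref{cost}. In the limit $L\to\infty$, the quantity $\Phi$ decreases by $\Gamma$, and the squared distance from $U(0)$ increases by less than $\theta\lambda^2\rho^2\le2\theta\Gamma$. So for large $L$ and a small enough perturbation we obtain a new multi-soliton for which $\Phi$ has decreased by at least $\Gamma/2$, and the squared distance has increased by at most $3\theta\Gamma$.

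Since $\Gamma\ge d^2\rho^2/2$, the process stops after finitely many steps. The final squared distance is at most $6\theta E<\ep^2$.
\end{proof}

\subsection{Collecting the Energy in One Soliton}\label{collect}

\begin{prop*}
Let $U$ be a multi-soliton and $\ep>0$. There is a multi-soliton $U'$ with $\|U'(0)-U(0)\|<\ep$ such that the squares of all its outgoing speeds but the largest sum to less than $\ep^2$.
\end{prop*}

\begin{proof}
Put $a_0=\ep/4$ and $E_1=(\|U(0)\|+\ep)^2$. Choose $\theta\le\frac12$ with $\theta E_1<a_0^2/4$, and let $\rho_0=\rho_0(\theta)$. By Proposition~\ref{dissolve} there is a multi-soliton $U_o$ with $\|U_o(0)-U(0)\|<\ep/2$ whose outgoing speeds satisfy
\[
d_1<\dots<d_K<\rho_0a_0,\qquad\sum d_j^2\le E_1 .
\]
We build a diagram with root $U_o$. Draw the rays $x=d_jt$, and draw a free edge of speed $a_0$ from $(0,-1)$. This edge is the beginning of a broken line $\Lambda$.

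Suppose that $\Lambda$ has been drawn, with current speed $a_{j-1}\ge a_0$, up to the point $v_j$ at which it meets the $j$-th ray. We end that ray at $v_j$. Apply Theorem~\ref{fusion} with $\rho=d_j/a_{j-1}$, scale by $a_{j-1}$, and reverse. This gives a multi-soliton $U_{v_j}$ with these properties:
\begin{itemize}
\item its two largest incoming speeds are $a_{j-1}$ and $d_j$;
\item the squares of its other incoming speeds sum to less than $\theta d_j^2$;
\item the squares of all its outgoing speeds but the largest sum to less than $\theta d_j^2$.
\end{itemize}
By Corollary~\ref{stability}, these properties persist when the other incoming speeds vary in a small open set, with $a_{j-1}$ and $d_j$ fixed. We use this freedom in a moment. By conservation of energy the largest outgoing speed $a_j$ exceeds $a_{j-1}$. We continue $\Lambda$ from $v_j$ with speed $a_j$. If $j<K$, it next meets the ray of speed $d_{j+1}$. The other outgoing speeds at $v_j$ give discarded rays, and the other incoming speeds give free edges ending at $v_j$.

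We check (D2). Before $v_j$, the line $\Lambda$ lies to the left of the $j$-th ray. The new free edges are slower than this ray, so they lie to its right. They therefore miss $\Lambda$ and all earlier vertices, and they end before the later vertices. Choosing their speeds outside a finite set, we make them avoid all crossings and starting points of the retained edges drawn so far. This also excludes overlaps, so (D2) holds.

Condition (D1) holds by construction. All retained edges lie on $\Lambda$ or to its right, and all speeds of $\Lambda$ are at least $a_0$. The squared speeds of the discarded rays sum to less than $\theta E_1<a_0^2/4$. Hence (D3) holds with $a=a_0/2$.

Let $W_L$ be given by Theorem~\ref{gluing}. By \eqref{cost},
\[
\lim\|W_L(0)-U_o(0)\|^2\le a_0^2+\theta E_1<\ep^2/4 .
\]
The only retained ray has speed $a_K$, so the largest outgoing speed of $W_L$ tends to $a_K$. By \eqref{cost} and conservation of energy at each vertex, the energy of $W_L$ tends to $a_K^2$ plus the sum of the squared speeds of the discarded rays. That sum is less than $\ep^2$. So $U'=W_L$ has the required properties for large $L$.
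\end{proof}

\subsection{The Mixing Theorem}\label{main}

\begin{thm*}
Let $s>1$, $E>0$, $u_0,u_1\in\Sigma_E$ and $\ep>0$. For every sufficiently large $T$ there are $\xi\in\R$ and $w\in\Sigma_E$, with $Aw\in C_c^\infty(\R)$, such that
\[
\|w-u_0\|<\ep,\qquad\|(S_Tw)(\cdot+\xi)-u_1\|<\ep .
\]
\end{thm*}

By Theorem~\ref{flow} the orbit of $w$ is the velocity of a smooth geodesic. So this is the theorem stated in the introduction.

\begin{proof}
By scaling we may assume that $E=1$. It suffices to prove the estimates with $O(\ep)$ in place of $\ep$, for small $\ep$ and with absolute constants.

Multi-solitons are dense in $\C$. By Proposition~\ref{collect} there is a multi-soliton $U$ with $\|U(0)-u_0\|<\ep$ whose outgoing speeds, apart from the largest one $c$, have squares summing to less than $\ep^2$. Then $c=1+O(\ep)$. Apply the same proposition to $u_1(-x)$ and reverse. After a scaling by $1+O(\ep)$ we obtain a multi-soliton $V$ such that $\|V(0)-u_1\|=O(\ep)$, the largest incoming speed of $V$ is exactly $c$, and the squares of its other incoming speeds sum to $O(\ep^2)$.

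Form the diagram with root $U$ and one further vertex $v=(1,c)$, labelled by $V$. As in Sect.~\ref{dissolve}, it satisfies (D1)--(D3). By \eqref{cost},
\[
\lim\|W_L(0)-U(0)\|=O(\ep),\qquad\lim\|W_L(0)\|^2=c^2+O(\ep^2).
\]
By Theorem~\ref{gluing}(1) and conservation of energy,
\[
\lim\|W_L(L+\tau_v,\cdot+cL+\xi_v)-V(0)\|^2=\lim\|W_L(0)\|^2-\|V(0)\|^2=O(\ep^2).
\]

Now scale $W_L$ by $\lambda_L=1/\|W_L(0)\|=1+O(\ep)$. The result has energy $1$. It is $O(\ep)$-close to $u_0$ at time $0$, and $O(\ep)$-close to a translate of $u_1$ at time $T(L)=(L+\tau_v)/\lambda_L$. The function $T(L)$ is continuous and tends to infinity, so it takes all large values. Finally, for each fixed $T$, the continuity of $S_T$ lets us replace the initial value by a nearby $w\in\Sigma_1$ with $Aw\in C_c^\infty$.
\end{proof}

\subsection{Generic Solutions}\label{generic}

\begin{cor*}
For all $u_0$ in a dense $G_\delta$-subset of $\Sigma_E$ and all $T>0$, the translates of $\{S_tu_0:t\ge T\}$ are dense in $\Sigma_E$, and so are those of $\{S_tu_0:t\le-T\}$. For such $u_0$,
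\[
\liminf_{t\to\pm\infty}\|S_tu_0\|_\infty=0,\qquad\limsup_{t\to\pm\infty}\|S_tu_0\|_\infty=\sqrt E .
\]
\end{cor*}

\begin{proof}
The space $\Sigma_E$ is complete and separable. Let $\mathcal V$ run through a countable base of nonempty open sets, and let $k\in\mathbb N$. The set of $u_0$ for which some translate of some $S_tu_0$ with $t\ge k$ lies in $\mathcal V$ is open by Theorem~\ref{flow} and dense by Theorem~\ref{main}. By reversal the same holds for $t\le-k$. Baire's theorem gives the first claim.

The second claim follows from \eqref{sup}. Indeed, $\Sigma_E$ contains the soliton $\sqrt E\,G$, and it contains sums of many distant solitons of arbitrarily small height.
\end{proof}

\subsection{Conservation Laws}\label{laws}

\begin{cor*}
Let $s>1$.
\begin{enumerate}
\item Let $F:\C\to\R$ be continuous, translation-invariant, and constant along all smooth solutions in $\C$. Then $F$ is a function of the energy. If $F$ is the restriction of a real-analytic function on $H^s(\R)$, then this function depends only on the energy on all of $H^s(\R)$.
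\item Let $f\in C^2([0,\infty))$ with $f(0)=0$, and suppose that $\sum f(c_i^-)=\sum f(c_i^+)$ for all multi-solitons. Then $f$ is a linear combination of $c$ and $c^2$.
\end{enumerate}
\end{cor*}

\begin{proof}
(1) By Theorem~\ref{main}, $F$ is constant on each $\Sigma_E$, that is, $F(u)=F(\|u\|\,G)$ on $\C$. Suppose that $F$ is real-analytic on $H^s$, and consider the span of $N\ge2$ distinct translates of $G$. Both sides are analytic on the connected complement of $0$ in this span, and they agree on an open orthant. So they agree on the span. The union of these spans is dense in $H^s$.

(2) Subtracting a combination of $c$ and $c^2$, we may assume that $f(c)=o(c^2)$ at $0$. Take the multi-soliton of Theorem~\ref{fusion} with $\theta=\frac12$ and largest incoming speed $c$. Scale it by any $\lambda>0$, and let $\rho\to0$. The hypothesis gives $f(\lambda c)-f(\lambda)=o(\rho^2)$, while $c-1$ is comparable to $\rho^2$ by \eqref{loss}. Hence $f'(\lambda)=0$, and $f=0$.
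\end{proof}

\section{Remarks on the Hypotheses}\label{remarks}

\subsection{The Camassa--Holm Equation}
For $s=1$, smooth solutions conserve $\int(u^3+uu_x^2)\,dx$, which is continuous on $H^1(\R)$. On a sum of distant solitons of heights $p_i$ it is close to $\frac43\sum p_i^3$, while the energy is close to $\sum p_i^2$. So it is not constant on $\Sigma_E$, and Theorem~\ref{main} fails. Among the orders $s\ge1$, the flow is therefore mixing in the above sense exactly when $s>1$.

\subsection{The Energy Norm}
The total momentum $P=\int m$ is conserved but is not continuous in the energy norm. Our perturbations have small energy, but their total momentum need not be small. This cannot be avoided. For $u\in\C$ of finite total momentum we have $\max u\ge E/P$ and
\[
\|u-G(\cdot-\xi)\|^2=E-2u(\xi)+1 .
\]
So a solution with both $E$ and $P$ close to $1$ stays close to the translates of $G$ forever. Part (2) of Corollary~\ref{laws} does not depend on a choice of norm: momentum and energy are the only additive collision invariants of class $C^2$.

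\subsection{Open Cases}
We have not treated momenta that change sign, the orders $s<1$, or the circle. For $s>3/2$ the flow is defined on all of $H^s(\R)$, and it is natural to ask whether it is transitive on whole spheres. The obstacle for our method is that solitons of opposite signs need not separate, so that Theorem~\ref{scattering} is not available.

\end{document}
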